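\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{remark}
\newtheorem{setup}[thm]{}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ord}{ord}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}

\title[Large groups and stable orbits]{Small arithmetic degrees: large groups and stable orbits}
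\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Kawaguchi--Silverman Conjecture (KSC) and the sAND Conjecture of Matsuzawa, Meng, Shibata and Zhang predict that every point of small arithmetic degree lies on a preperiodic subvariety of small dynamical degree. We prove two results of this kind on an arbitrary smooth projective variety over a number field. The first is the analogue of KSC for every finitely generated group of automorphisms whose Zariski closure on the N\'eron--Severi space has perfect (e.g.~semisimple) identity component. The second is KSC itself, for automorphisms and \'etale endomorphisms, at every point which is subexponentially stable at all places or lies on a stable manifold at one archimedean place. The proofs rest on a Liouville inequality for distributions supported on an orbit, and need neither a big eigenclass nor an equivariant fibration.
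\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec1}

Let $X\subseteq\PP^M$ be a smooth projective variety of dimension $n$ over a number field $K$, with hyperplane class $H$ and Weil height $h$. Put $h^+=1+h$. For a surjective endomorphism $f$ of $X$ and $x\in X(\overline K)$, the growth of degrees and of heights is measured by
$$\delta_f=\lim_{k\to\infty}((f^k)^*H\cdot H^{n-1})^{1/k},\qquad \alpha_f(x)=\lim_{k\to\infty}h^+(f^k(x))^{1/k}.$$
One always has $\alpha_f(x)\le\delta_f$. Let $Z_f$ be the set of points where the inequality is strict. The following was proposed in \cite{KS16}.

\begin{conj}[{\bf KSC}]\label{conj_ks}
No point of $Z_f$ has a Zariski dense forward orbit.
\end{conj}

Matsuzawa, Meng, Shibata and Zhang strengthened it as follows \cite[Conjectures 1.3 and 8.1]{MMSZ}.

\begin{conj}[{\bf sAND}]\label{conj_sand}
The points of $Z_f$ of bounded degree over $K$ lie on finitely many $f$-preperiodic subvarieties whose dynamical degree is less than $\delta_f$.
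\end{conj}

They verified this for surfaces, abelian varieties, Hyperk\"ahler varieties, Mori dream spaces and several other classes, extending results on KSC such as \cite{Kaw08, LS21, MZ22}; see \cite{Mat23} for a survey. Those proofs use the geometry of $X$ to reach an abelian variety or a big divisor with a canonical height, so that Northcott's theorem applies. Big divisors also underlie the work on non-elementary groups of surface automorphisms \cite{CD24} and on abelian groups of maximal rank \cite{HZ23}. On a general $X$, the arithmetic degree of a dense orbit is a ratio of consecutive dynamical degrees \cite{SXY25} (see also \cite{MW24}), but it need not be known which one. The difficulty is that the leading nef class is usually not big, and is not known to define a fibration.

We give a method that works with a class which is only nef. It applies to one map or to several, so we first extend the definitions; see \cite{Kaw06, Mel19} for closely related notions.

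\begin{defn}\label{defn_system}
A \emph{system} $\F=(f_1,\dots,f_r)$ is a finite family of surjective endomorphisms of $X$. A \emph{word} of length $|g|=k$ is one of the $r^k$ compositions $g=f_{i_1}\circ\cdots\circ f_{i_k}$. For $x\in X(\overline K)$ and a subvariety $Y$ of dimension $e\ge1$, set
$$u_k(Y)=\frac1{r^k}\sum_{|g|=k}g^*H\cdot H^{e-1}\cdot Y,\qquad \delta_\F(Y)=\limsup_{k\to\infty}u_k(Y)^{1/k},$$
$$\alpha_\F(x)=\limsup_{k\to\infty}\Big(\frac1{r^k}\sum_{|g|=k}h^+(gx)\Big)^{1/k}.$$
Put $\delta_\F(Y)=1$ if $Y$ is a point, $\delta_\F=\delta_\F(X)$, and $Z_\F=\{x\mid\alpha_\F(x)<\delta_\F\}$. We call $Y$ \emph{slow} if $\delta_\F(Y)<\delta_\F$.
\end{defn}

For $r=1$ we recover $\delta_f$, $\alpha_f$ and $Z_f$, and a preperiodic subvariety is slow exactly when its dynamical degree is less than $\delta_f$.

Our main results are Theorems \ref{ThmA}, \ref{ThmB} and \ref{ThmC}. The first one settles the analogue of KSC for large groups, in every dimension.

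\begin{thm}\label{ThmA}
Let $\F$ be a system of automorphisms of $X$ which is closed under inversion, and $\Gamma$ the group it generates. Assume that the Zariski closure of $\Gamma$ in $\GL(\N^1(X))$ has perfect (e.g.~semisimple) identity component. Then $x\in Z_\F$ if and only if every irreducible component of the Zariski closure of $\Gamma x$ is slow. In particular, $\alpha_\F(x)=\delta_\F$ whenever $\Gamma x$ is Zariski dense.
\end{thm}

Next we consider a single map. Let $v$ be a place of $K(x)$ and $\dist_v$ the chordal distance on $X(\C_v)$. We say that $x$ is \emph{subexponentially stable at $v$} if for every $\epsilon>0$ there is $c>0$ such that, for all $k\ge0$ and $y\in X(\C_v)$,
$$\dist_v(y,x)\le ce^{-\epsilon k}\ \Longrightarrow\ \dist_v(f^k(y),f^k(x))\le\epsilon .$$
This holds if $x$ is in the $v$-adic Fatou set. In particular it is automatic at every place of good reduction.

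\begin{thm}\label{ThmB}
Let $f$ be an automorphism, or any \'etale endomorphism, of $X$. Let $x\in Z_f$, and assume one of the following.
\begin{itemize}
\item[(1)] The point $x$ is subexponentially stable at every place.
\item[(2)] At one archimedean place $v$, we have $\dist_v(f^k(x),f^k(P))=O(\theta^k)$ for some periodic point $P\in X(\C)$ and some $\theta<1$.
\end{itemize}
Then $x$ lies on an $f$-preperiodic subvariety of dynamical degree less than $\delta_f$. Hence Conjecture \ref{conj_ks} holds at every point satisfying {\rm(1)} or {\rm(2)}.
\end{thm}

Theorem \ref{ThmA} is deduced from the next result, which has no hypothesis on the size of the system or on the local behaviour of the orbit.

\begin{thm}\label{ThmC}
Let $\F$ be a system of \'etale endomorphisms of $X$ and $x\in Z_\F$. Then the orbit of $x$ meets a slow subvariety $W$ such that
$$\#\{gW\mid |g|\le T\}=O(T^n).$$
If $\F$ consists of automorphisms and is closed under inversion, then the group it generates acts on the set of translates of $W$ through a virtually nilpotent quotient.
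\end{thm}

\begin{rem}\label{rem_short}\
\begin{enumerate}
\item We do not prove Conjecture \ref{conj_ks} for a general point of a general automorphism. Section \ref{sec_further} explains where the method stops.
\item Our theorems produce the subvarieties predicted by Conjecture \ref{conj_sand}, but do not show that finitely many of them suffice.
\end{enumerate}
\end{rem}

The proofs have two steps. On each subvariety which is not slow, we construct a section that is very small on a $p$-adic ball (Section \ref{sec_small}). This is a form of the determinant method \cite{BP89, HB02}. We then construct a distribution, supported on finitely many orbit points, whose norm is very small at one place. Multiplying it by powers of the small sections reduces it to a vector at a single point, which violates the product formula (Section \ref{sec_liouville}). The use of auxiliary functionals goes back to Waldschmidt \cite{Wal91}, and the argument is in the spirit of the pseudoconcavity results of Bost and Charles \cite{BC22}. We also use $p$-adic interpolation of iterates \cite{Poo14}, which was applied to groups by Cantat and Xie \cite{CX18}.

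\section{Preliminaries}\label{sec_prelim}

\begin{setup}\label{notation} {\bf Notation and Conventions}
\begin{itemize}
\item We fix a system $\F$, and write $\delta=\delta_\F$, $Z=Z_\F$ and $\Phi=\frac1r\sum f_i^*$. We assume $\delta>1$, since otherwise $Z$ is empty and no subvariety is slow.

\item A \emph{subvariety} is an irreducible closed subset of $X_{\overline K}$. A \emph{$K$-subvariety} is an integral closed subscheme of $X$. It is slow if its geometric components are.

\item The letter $C$ denotes constants which may change from line to line.

\item For a place $w$ of a number field $L$, the absolute value $|\cdot|_w$ extends the usual one on $\Q$, and $n_w=[L_w:\Q_w]/[L:\Q]$. Vectors carry the maximum norm.

\item Set $\dist_v(x,y)=\max_{i,j}|x_iy_j-x_jy_i|_v/(\|x\|_v\|y\|_v)$. If $\dist_v(x,y)\le\frac12$ and $|x_i|_v=\|x\|_v$, then $|y_i|_v\ge\frac12\|y\|_v$, and $|y_i|_v=\|y\|_v$ when $v$ is finite. Each $f_i$ is Lipschitz at every place and non-expanding at almost all places.

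\item A \emph{monomial bundle} is a line bundle $\Lambda=\sum_g a_g\,g^*H$ with integers $a_g\ge0$. Its \emph{depth} is the largest length of a word that occurs, and $|\Lambda|=\sum a_g$. It carries the metrics induced by the maximum norm on the homogeneous coordinates $X_i$. Thus its \emph{monomials}, the products of the sections $X_i\circ g$, have norm at most $1$ everywhere. Put $h_\Lambda(y)=\sum a_gh(gy)$ and $h^+_\Lambda=h_\Lambda+|\Lambda|$. For a non-zero vector $\vartheta$ in the fibre $\Lambda(y)$, the product formula reads
\begin{equation}\label{eq_product}
\sum_w n_w\log\|\vartheta\|_w=-h_\Lambda(y).
\end{equation}

\item A place $\p$ of $K$ over an odd prime $p$ is \emph{good} if $X\subseteq\PP^M$ has smooth reduction and each $f_i$ extends to the model, as an \'etale map if $f_i$ is \'etale. Almost all places are good. A \emph{$\p$-adic ball} is a set $B=\{y\mid\dist_\p(y,a)\le|p|\}$ with $a\in X(K)$. Suitable affine-linear functions $t=(t_1,\dots,t_n)$ on a standard chart identify the residue class of $a$ with the open unit polydisc, with $t(a)=0$. Then $s=t/p$ identifies $B$ with the closed unit polydisc.
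\end{itemize}
\end{setup}

\begin{lem}\label{lem_basic}\
\begin{itemize}
\item[(1)] If $Y$ is slow, then so are its subvarieties and the $f_i(Y)$. Also $f_i(Z)\subseteq Z$.
\item[(2)] Let $Y$ be a closed set with $f_i(Y)\subseteq Y$ for all $i$, and let $Y_j$ be its components. Then $\alpha_\F(y)\le\max_j\delta_\F(Y_j)$ for all $y\in Y$.
\end{itemize}
\end{lem}

\begin{proof}
(1) A subvariety $Y'\subseteq Y$ is a component of a proper intersection of $Y$ with hypersurfaces. So, if $\dim Y'\ge1$, every class $D$ which is nef on $Y$ satisfies
\begin{equation}\label{eq_sub}
D\cdot H^{\dim Y'-1}\cdot Y'\le C\,D\cdot H^{\dim Y-1}\cdot Y .
\end{equation}
Since $CH-f_i^*H$ is ample, the projection formula gives $u_k(f_i(Y))\le Cu_{k+1}(Y)$. The last assertion follows from the definition of $\alpha_\F$.

(2) Let $\beta>\max_j\delta_\F(Y_j)$. By \eqref{eq_sub}, a non-zero nef class on $Y$ has positive degree on some $Y_j$. Hence $\beta^{-k}\Phi^kH\to0$ in $\N^1(Y)$, and $\beta^kH-\Phi^kH$ is ample on $Y$ for some $k$. Thus $r^{-k}\sum_{|g|=k}h(gy)\le\beta^kh(y)+O(1)$ on $Y$. Now iterate.
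\end{proof}

The next lemma turns the definitions into uniform estimates.

\begin{lem}\label{lem_rec}
There are constants $1<\beta<\beta'<\delta$ and $C$ such that, for all $k\ge0$:
\begin{itemize}
\item[(1)] $r^{-k}\sum_{|g|=k}h^+(gy)\le C\beta^kh^+(y)$ for every $y\in Z$.
\item[(2)] $u_k(Y)\ge\beta'^k(2\deg Y)^{-C}$ for every $K$-subvariety $Y$ which is not slow.
\end{itemize}
\end{lem}

\begin{proof}
The group $\Pic(X)$ is finitely generated. Let $P$ be the characteristic polynomial of $\Phi$ on $\Pic(X)_\Q$. Write $P=P_1P_2$, where the roots of $P_1$ have modulus $\ge\delta$ and those of $P_2$ have modulus $<\delta$. Choose $1<\beta<\beta'<\delta$ with $\beta$ larger than the moduli of the roots of $P_2$. Polynomials act on sequences through the shift $\mathsf S$.

(1) Put $a_k=r^{-k}\sum_{|g|=k}h(gy)$. Since $P(\Phi)H=0$, the sequence $Pa$ is bounded independently of $y$. If $|\mu|\ge\delta$ and $\limsup|b_k|^{1/k}<\delta$, then
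$$b_k=-\sum_{j\ge0}\mu^{-j-1}((\mathsf S-\mu)b)_{k+j}.$$
Applying this to each root of $P_1$ shows that $P_2a$ is bounded independently of $y\in Z$. The initial terms of $a$ are $O(h^+(y))$, and (1) follows.

(2) The sequence $b=P_2u(Y)$ is non-zero, and $P_1b=0$. Put $d=\deg P_1$. The numbers $b_0,\dots,b_{d-1}$ lie in a fixed number field, have bounded denominators, and have conjugates of size $O(\deg Y)$. So one of them has modulus at least $(2\deg Y)^{-C}$. Running the recurrence backwards gives $\max_{i<d}|b_i|\le C\beta'^{-k}\max_{i<d}|b_{k+i}|$. Finally $|b_{k+i}|\le Cu_k(Y)$, because $u_{k+1}(Y)\le Cu_k(Y)$.
\end{proof}

\begin{lem}\label{lem_spread}
A slow subvariety which meets $Z$ has all its $\overline K$-points in $Z$.
\end{lem}

\begin{proof}
Two points of a subvariety lie on an irreducible curve in it. So let $E$ be the normalization of a slow curve, with a point $x$ lying over $Z$. Enlarge $K$ and choose $\pi:E\to\PP^1$, of degree $q$, whose only pole is $x$. View a word $g$ as a map $E\to\PP^M$, of degree $\Delta$. Consider the norm form
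$$P(t;U)=\prod_{\pi(c)=t}\Big(\sum_iU_i\,X_i(gc)\Big).$$
It has degree $q$ in $U$, and its coefficients are coprime polynomials in $t$ of degree at most $\Delta$. Fix homogeneous coordinates $a$ of $gx$, and scale $P$ so that the coefficient of $t^\Delta$ is $(\sum a_iU_i)^q$.

There are $R_v\ge1$ such that $|\pi(c)|_v>R_v$ implies $\dist_v(gc,gx)\le\frac12$ for archimedean $v$, and $\dist_v(gc,gx)<1$ for finite $v$. We can take $R_v=1$ outside a finite set independent of $g$, and $\log R_v\le C(|g|+1)$ on that set. Choose $i$ with $|a_i|_v=\|a\|_v$. On $|t|_v>R_v$, the coefficient $P_i(t)$ of $U_i^q$ does not vanish, and it bounds the other coefficients up to a factor $C$. Its roots therefore have size at most $R_v$, and its leading coefficient is $a_i^q$. By Cauchy's inequality, all coefficients of $P$ are at most $C\|a\|_v^q(2R_v)^\Delta$. The factors $C$ and $2$ are absent at finite places.

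Sum over $v$, and evaluate at $t=\pi(y)$ for a point $y\ne x$. The linear form attached to $gy$ divides $P(\pi(y);U)$, so Gelfond's inequality gives
$$h(gy)\le q\,h(gx)+C_y(|g|+1)\Delta .$$
Averaging over the words of length $k$ shows that $y$ lies over $Z$.
\end{proof}

We shall replace $x$ by a general point of a slow subvariety through it. The following lemma does this with controlled height. The degree of the new point will not matter.

\begin{lem}\label{lem_close}
Let $W$ be a subvariety defined over $K$, let $x\in W(K)$, and let $S$ be a finite set of places of $K$. There is $C$ such that, for each $\kappa\ge1$, the points $y\in W(\overline K)$ with
$$h(y)\le C\kappa\quad\text{and}\quad\dist_w(y,x)\le e^{-2\kappa}\ \text{ for all places $w$ of $K(y)$ above $S$}$$
are Zariski dense in $W$. We call such points \emph{$\kappa$-close}.
\end{lem}

\begin{proof}
We may assume $e=\dim W\ge1$. Take a divisorial valuation of $K(W)$ centred at $x$, and units $u=(u_1,\dots,u_{e-1})$ with algebraically independent residues. The valuation is then a place of the function field in one variable $K(W)/K(u)$. By Riemann--Roch, it is the only zero of some $\tau\in K(W)$.

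Let $z$ be an affine coordinate, normalized so that $z(x)=0$. It vanishes at the only place above $\tau=0$. Its characteristic polynomial over $K(u,\tau)$ thus gives a relation
$$A(u,\tau)z^q+\tau\sum_{l<q}A_l(u,\tau)z^l=0$$
with polynomials $A,A_l$ and $A(u,0)\ne0$. After translating $u$, we have $A(0,0)\neq0$ for each coordinate $z$.

Pick $\theta\in K^*$ with $|\theta|_v\le e^{-1}$ for all $v\in S$. For $m\ge1$, consider the general points $y$ at which each of $u_1,\dots,u_{e-1},\tau$ is $\theta^m$ times a root of unity. They are Zariski dense. For large $m$ the relations give $h(y)\le Cm$, and $|z(y)|_w\le Ce^{-m/q}$ for $w$ above $S$. Take $m=\lceil C\kappa\rceil$.
\end{proof}

\section{Small sections}\label{sec_small}

Fix a good place $\p$ and a $\p$-adic ball $B$. Constants in this section do not depend on $B$. We use two bounds for the Hilbert function $\mathcal H$ of a reduced projective scheme of pure dimension $e$ and degree $\Delta$, in characteristic zero:
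\begin{equation}\label{eq_hilb}
\mathcal H(m-1)\le\Delta\,m^e,\qquad \mathcal H(2\Delta)\ge\Delta^{e+1}/e!.
\end{equation}
The first follows from Chardin's bound $\mathcal H(m)\le\Delta\binom{m+e}{e}$ \cite{Cha89}. The second follows by projecting birationally to a hypersurface of degree $\Delta$.

\begin{lem}\label{lem_small}
Let $T\ge1$ and let $Y$ be a $K$-subvariety which is not slow. Then there are a monomial bundle $\Lambda_Y$, a section $\sigma_Y\in H^0(X,\Lambda_Y)$ and an analytic section $\sigma_Y'$ of $\Lambda_Y$ over $B$ such that:
\begin{itemize}
\item[(1)] The depth of $\Lambda_Y$ and $\log|\Lambda_Y|$ are at most $C(T+\log\deg Y)$.
\item[(2)] $\sigma_Y|_Y\ne0$, and $\sigma'_Y\equiv\sigma_Y$ modulo the ideal of $Y$.
\item[(3)] For every $y\in Z$ with $h^+(y)\le e^T$,
$$n_\p\log\sup_B\|\sigma'_Y\|_\p+\sum_{v\ne\p}n_v\log\sup_{X(\C_v)}\|\sigma_Y\|_v<-h^+_{\Lambda_Y}(y).$$
\end{itemize}
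\end{lem}

\begin{proof}
Let $e=\dim Y\ge1$. For an integer $k$ to be chosen, put
$$a=\lceil(r\beta)^k\rceil,\qquad A=aH+\sum_{|g|=k}g^*H,\qquad \Delta=A^e\cdot Y,\qquad \Lambda_Y=2\Delta A .$$
By Lemma \ref{lem_rec}, for $y$ as in (3),
\begin{equation}\label{eq_two}
h^+_{\Lambda_Y}(y)\le Ca\Delta e^T,\qquad \Delta\ge a^{e-1}r^ku_k(Y)\ge \tfrac12a^e(\beta'/\beta)^k(2\deg Y)^{-C}.
\end{equation}
The monomials of $A$ embed $X$ in a projective space. By \eqref{eq_hilb}, we can choose $R=\lceil\Delta^{e+1}/e!\rceil$ monomials of $\Lambda_Y$ which are linearly independent on $Y$. Let $m$ be the largest integer with $2[K:\Q]\,m^e\deg Y\le R$. By \eqref{eq_two},
\begin{equation}\label{eq_m}
m+1\ge a\Delta\,(\beta'/\beta)^{k/e}(2\deg Y)^{-C}.
\end{equation}

Some monomial $\varepsilon$ has norm $1$ on the residue class containing $B$. Divided by $\varepsilon$, each monomial becomes a series in $\OO_\p[[t]]$. Truncate it to degree less than $m$, and restrict the resulting polynomial to $Y$. These restrictions lie in the image $\mathcal M$ of the polynomials of degree less than $m$ over $\OO_\p$. This is a free $\OO_\p$-module of rank at most $m^e\deg Y$, by \eqref{eq_hilb}. So $\mathcal M/p^m\mathcal M$ has at most $p^{n_\p mR/2}$ elements.

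By the box principle, there is a non-trivial combination $\sigma_Y$ of the $R$ monomials, with integer coefficients of size at most $p^{n_\p m/2}$, whose truncation is $p^mQ+Q'$. Here $Q$ is integral and $Q'$ vanishes on $Y$. Put $\sigma'_Y=\sigma_Y-\varepsilon Q'$. Then (2) holds, and $\|\sigma_Y'\|_\p\le p^{-m}$ on $B=\{|t|\le|p|\}$. The left side of (3) is therefore at most
$$-\tfrac12n_\p m\log p+\log R .$$
Since $\log R\le C\Delta$, the estimates \eqref{eq_two} and \eqref{eq_m} give (3) for $k=\lceil C(T+\log\deg Y)\rceil$ with $C$ large. Finally $\Delta\le C^k\deg Y$, so (1) holds.
\end{proof}

\begin{cor}\label{cor_tree}
There is a constant $C_0$ with the following property. For each $T\ge1$ there is a finite set $\Y_T\ni X$ of $K$-subvarieties such that, for every $Y\in\Y_T$ which is not slow, $\Lambda_Y$ has depth at most $C_0T$ and the components of $Y\cap\operatorname{div}\sigma_Y$ belong to $\Y_T$.
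\end{cor}

\begin{proof}
Start with $X$ and apply Lemma \ref{lem_small} repeatedly. By (1), each component $Y'$ of $Y\cap\operatorname{div}\sigma_Y$ satisfies $\log\deg Y'\le C(T+\log\deg Y)$. The dimension drops at each step.
\end{proof}

\section{A Liouville inequality for distributions}\label{sec_liouville}

\begin{setup}\label{setting} {\bf Setting.}
From now on all $f_i$ are \'etale and $x\in Z$. Among the slow subvarieties which meet the orbit of $x$, choose $W$ of the largest dimension. Replace $x$ by a point of its orbit lying on $W$. By Lemmas \ref{lem_basic} and \ref{lem_spread}, every $gW$ is slow and consists of points of $Z$.

Enlarge $K$ so that it is totally imaginary and $x$, $W$ are defined over it. Near $x$, write $X$ in an affine chart by $M-n$ equations whose Jacobian minor $J$ in the last $M-n$ variables does not vanish at $x$. Fix a good place $\p$. Fix also a finite set $S$ of places, containing $\p$ and the archimedean places, outside which the $f_i$ are non-expanding and the equations are integral. Constants may depend on all these data.

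Let $\kappa\ge\kappa_0$, with $\kappa_0$ large, and let $y\in W(L)$ be $\kappa$-close. Let $\varphi(z)$ be the local parametrization of $X$ with $\varphi(0)=y$ whose first $n$ coordinates are those of $y$ plus $z$. There are radii $r_w\le1$, almost all equal to $1$, with
$$\sum_wn_w\log r_w^{-1}\le C\kappa,\qquad r_w\ge e^{-C\kappa}\ \text{ for $w$ above $S$},$$
such that $\varphi$ converges on the polydisc $\mathbb D_w=\{\|z\|_w<r_w\}$. Moreover $\varphi(\mathbb D_w)$ is within $e^{-\kappa}$ of $x$ if $w$ is above $S$, and lies in the residue class of $y$ otherwise. Above $S$ this is the implicit function theorem near $x$. Elsewhere Hensel's lemma allows $r_w=(|J(y)|_w\max(1,\|y\|_w)^{-C})^{C}$, and we use $h(y)\le C\kappa$.

Choose $C_1$ such that $h^+(gy)\le e^{C_1T}$ whenever $|g|\le T$, $\kappa\le e^T$ and $y$ is $\kappa$-close. Put $C_2=1+C_0C_1$.
\end{setup}

\begin{defn}\label{defn_conf}
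A \emph{configuration} consists of numbers $T$ and $\kappa$ with $\kappa_0\le\kappa\le e^T$, words $g_1,\dots,g_N$ of length at most $T$, a place $v_0\in S$, and a set $U\subseteq X(\C_{v_0})$ identified with a unit polydisc by analytic coordinates $s$. We require:
\begin{itemize}
\item[(a)] The $g_jW$ are distinct, and the $g_jx$ lie in one $\p$-adic ball $B$.
\item[(b)] If $v\in S$, $\dist_v(x',x)\le e^{-\kappa}$ and $|g|\le C_2T$, then $\dist_v(gx',gx)\le\frac12$.
\item[(c)] Either $(v_0,U)=(\p,B)$, or $v_0$ is archimedean. Each word of length at most $C_2T$ maps $U$ into a ball of radius $\frac12$. Each $g_j$ maps the ball of radius $e^{-\kappa}$ about $x$ into $U$, and on that ball the differential of $s\circ g_j$ has inverse of norm at most $e^\kappa$.
\end{itemize}
For $(v_0,U)=(\p,B)$, condition (c) follows from good reduction.
\end{defn}

Given a configuration, put $\Y=\Y_{C_1T}$. By Lemma \ref{lem_close}, we can choose a $\kappa$-close $y\in W$ so general that the \emph{nodes} $y_j=g_jy$ are distinct, and that a geometric component $Y$ of a member of $\Y$ contains $y_j$ only if it contains $g_jW$. If such a $Y$ is slow and contains $y_j$, then $Y=g_jW$ by the maximality of $\dim W$. So (a) gives:
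\begin{equation}\label{eq_one}
\text{a slow geometric component of a member of $\Y$ contains at most one node.}
\end{equation}
Let $L$ be a number field over which $y$ and all these components are defined.

For $k\ge1$, put $R_k=N\binom{k+n-1}{n}$. To $c=(c_{j,\nu})\in L^{R_k}$ we attach the distribution
$$\xi_c(F)=\sum_{j=1}^N\sum_{|\nu|<k}c_{j,\nu}\,[z^\nu]\,(F\circ g_j\circ\varphi),$$
where $F$ is a collection of germs at the nodes and $[z^\nu]$ extracts a Taylor coefficient. As the $g_j$ are \'etale, $\xi_c\ne0$ for $c\neq0$. By Cauchy's inequality,
\begin{equation}\label{eq_cauchy}
|\xi_c(F)|_w\le R_k\,r_w^{-k}\,\|c\|_w\,\max_j\sup_{g_j\varphi(\mathbb D_w)}|F|_w,
\end{equation}
without the factor $R_k$ at finite places. For $w|v_0$, let $\|\xi_c\|_w$ be the norm of $\xi_c$ as a functional on the bounded analytic functions on $U$.

\begin{prop}\label{prop_liouville}
There is a constant $C$, independent of the configuration and of $y$, such that for all large $k$ and all non-zero $c\in L^{R_k}$,
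$$\mathcal E(c):=\sum_{w|v_0}n_w\log\|\xi_c\|_w+\sum_{w\nmid v_0}n_w\log\|c\|_w\ \ge\ -C\kappa k .$$
\end{prop}

\begin{proof}
If $\Sigma$ is a section of a line bundle $\Lambda$, then $(\Sigma\xi_c)(F)=\xi_c(\Sigma F)$ is a distribution on germs of $\Lambda^{-1}$. We say that a distribution is \emph{carried by} a closed subscheme if it is killed by its ideal.

\medskip\noindent
{\bf Step 1.} We multiply $\xi_c$ by a section so that it stays non-zero and is supported at one node.

At first $\xi_c$ is carried by $X\in\Y$. Suppose that a non-zero multiple $\eta$ of $\xi_c$ is carried by some $Y\in\Y$ which is not slow. The nodes belong to $Z$, satisfy $h^+(y_j)\le e^{C_1T}$, and lie in $B$ at every place above $\p$. By Lemma \ref{lem_small} and \eqref{eq_product}, $\sigma_Y$ vanishes at every node on $Y$. So there is a largest integer $a_Y\ge0$ with $\sigma_Y^{a_Y}\eta\ne0$. This distribution is carried by the scheme $Y\cap\operatorname{div}\sigma_Y$.

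The ideal of that scheme contains a product $I_1\cdots I_l$ of ideals of its components, with repetitions. Take the least $i$ such that $I_1\cdots I_i$ kills $\sigma_Y^{a_Y}\eta$. Multiplying by a suitable product of fixed homogeneous generators of $I_1,\dots,I_{i-1}$ gives a non-zero distribution carried by one component. This component is again in $\Y$.

After at most $n$ steps we reach a slow member of $\Y$. In the same way we pass to one of its geometric components. By \eqref{eq_one}, we obtain a non-zero distribution $\eta=\Sigma\xi_c$ supported at a single node $y_j$, where
$$\Sigma=\tau\prod_Y\sigma_Y^{a_Y}\in H^0(X_L,\Lambda),\qquad\Lambda=(\deg\tau)H+\sum_Ya_Y\Lambda_Y .$$
The form $\tau$ lies in a finite set which is independent of $k$ and $c$.

Above $\p$, let $\Sigma'$ be obtained by replacing each $\sigma_Y$ with $\sigma'_Y$. Then $\Sigma'\xi_c=\eta$ too, because $\sigma_Y$ is only applied to distributions carried by $Y$. Let $s_w$ be the supremum of $\|\Sigma'\|_w$ on $B$ if $w|\p$, and the supremum of $\|\Sigma\|_w$ on $X$ otherwise. By Lemma \ref{lem_small}(3),
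\begin{equation}\label{eq_sw}
\sum_wn_w\log s_w\le-h_\Lambda(y_j)-|\Lambda|+O(1),
\end{equation}
where $O(1)$ is independent of $k$ and $c$.

\medskip\noindent
{\bf Step 2.} We apply the product formula to a leading coefficient of $\eta$.

Use $z$ as coordinates at $y_j$, through $g_j\circ\varphi$. Choose $\nu$ with $z^\nu\eta\ne0$ and $|\nu|$ maximal. Then $|\nu|<k$, and $\eta$ kills all germs of order greater than $|\nu|$. So there is a non-zero vector $\vartheta\in\Lambda(y_j)$ with
$$\eta(z^\nu\varepsilon)=\langle\vartheta,\varepsilon(y_j)\rangle$$
for every local frame $\varepsilon$ of $\Lambda^{-1}$. In this formula we may replace each $z_i$ by any function that vanishes at $y_j$ and has the same differential there.

Let $w\nmid v_0$. The depth of $\Lambda$ is at most $(C_2-1)T$. Use (b) above $S$, and the non-expansion of the $f_i$ elsewhere. We find a monomial of $\Lambda$ whose inverse $\varepsilon$ satisfies $1\le\|\varepsilon\|_w\le2^{|\Lambda|}$ on $g_j\varphi(\mathbb D_w)$, with $\|\varepsilon\|_w=1$ if $w$ is finite. Apply \eqref{eq_cauchy} to the germ $\Sigma z^\nu\varepsilon$ at $y_j$ (with $\Sigma'$ for $\Sigma$ if $w|\p$), and to zero at the other nodes. This gives
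$$\|\vartheta\|_w\le2^{|\Lambda|}R_k\,r_w^{-k}\,s_w\,\|c\|_w,$$
without the first two factors at finite places.

Let $w|v_0$. By (c), there is such a frame $\varepsilon$ on the whole of $U$. Also by (c), we can replace the $z_i$ by linear forms in $s-s(y_j)$ which are bounded by $e^{C\kappa}$ on $U$. Hence
$$\|\vartheta\|_w\le2^{|\Lambda|}e^{C\kappa k}\,s_w\,\|\xi_c\|_w,$$
without the first factor if $w$ is finite.

Sum the logarithms of these bounds. By \eqref{eq_product} and \eqref{eq_sw}, the terms involving $\Lambda$ drop out, and we get $0\le\mathcal E(c)+C\kappa k+\log R_k+O(1)$.
\end{proof}

Minkowski's theorem supplies an inequality in the other direction.

\begin{cor}\label{cor_gain}
Let $G>0$. Suppose that for all large $k$ and each $w|v_0$ there are at most $R_k/2$ linear forms $\ell$ on $L_w^{R_k}$, of norm at most $1$, such that
$$\|\xi_c\|_w\le e^{C'\kappa k}\max\big(\max_\ell|\ell(c)|_w,\ e^{-Gk}\|c\|_w\big)\quad\text{for all }c.$$
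Then $G\le C\kappa$, where $C$ depends on $C'$ but not on the configuration.
\end{cor}

\begin{proof}
For $w|v_0$, put $\|c\|'_w=\max(\|c\|_w,e^{Gk}\max_\ell|\ell(c)|_w)$. For other $w$, put $\|c\|_w'=\|c\|_w$. By the box principle, passing from $\|\cdot\|_w$ to $\|\cdot\|'_w$ lowers the logarithmic volume of the unit ball by at most $[L_w:\Q_w]R_k(Gk/2+O(1))$. The adelic form of Minkowski's convex body theorem \cite{BV83} gives $c\ne0$ with
$$\sum_wn_w\log\|c\|'_w\le\tfrac12n_{v_0}Gk+O(1).$$
The error depends on $L$ but not on $k$. For this $c$ we have $\mathcal E(c)\le C'\kappa k-\frac12n_{v_0}Gk+O(1)$. Compare with Proposition \ref{prop_liouville} and let $k\to\infty$.
\end{proof}

\begin{cor}\label{cor_cluster}
Suppose that every $g_j$ maps the $v_0$-adic ball of radius $e^{-\kappa}$ about $x$ into $\{\|s\|\le e^{-\lambda}\}\subseteq U$, with $\lambda\ge1$. Then $\lambda N^{1/n}\le C\kappa$.
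\end{cor}

\begin{proof}
By \eqref{eq_cauchy}, the linear form $c\mapsto\xi_c(s^\gamma)$ has norm at most $e^{C\kappa k}e^{-\lambda|\gamma|}$. Let $m$ be the largest integer with $\binom{m+n-1}{n}\le R_k/2$. Then $m\ge(N/3)^{1/n}k$ for large $k$. Take the forms with $|\gamma|<m$, divided by $e^{C\kappa k}$. Expanding functions on $U$ in powers of $s$, we see that Corollary \ref{cor_gain} applies with $G=\frac12\lambda(N/3)^{1/n}$.
\end{proof}

\section{Stable orbits; Proof of Theorem \ref{ThmB}}\label{sec_stable}

We use the following interpolation theorem.

\begin{thm}[{\cite{Poo14}}]\label{thm_poonen}
Let $p$ be odd, and let $g\in\OO_\p\langle s\rangle^n$ be congruent to the identity modulo $p$. Then there is $\Psi\in\OO_\p\langle u,s\rangle^n$ with $\Psi(j,\cdot)=g^j$ for all integers $j\ge0$.
\end{thm}

The identity $\Psi(u+u',\cdot)=\Psi(u,\Psi(u',\cdot))$ holds for non-negative integers, so it holds in general.

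\begin{proof}[Proof of Theorem \ref{ThmB}]
Take $\F=(f)$ and $W$ as in \ref{setting}. It suffices to show that $W$ or $x$ is preperiodic. Indeed, the original point then lies on a component of an iterated preimage of it, and such a component is preperiodic and slow. So suppose that the $f^j(W)$ are distinct and that $x$ is not preperiodic.

The hypotheses, and the properties of $W$, persist if we replace $(x,W)$ by $(f^i(x),f^i(W))$ and $f$ by an iterate. The reduction of $f$ at $\p$ is \'etale. So we may assume that $f$ fixes $x$ modulo $p^2$, and that its differential at $x$ is the identity modulo $p$. Then $f$ preserves the $\p$-adic ball $B$ about $x$, and it is congruent to the identity modulo $p$ in the coordinates $s$.

\medskip\noindent
{\bf Case (1).} Fix $\epsilon>0$ and let $N$ be large. Take $g_j=f^{pj}$ for $1\le j\le N$, $T=pN$, $\kappa=\epsilon T$ and $(v_0,U)=(\p,B)$. Condition (b) of Definition \ref{defn_conf} holds by subexponential stability.

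Let $\Psi$ be the flow given by Theorem \ref{thm_poonen}. Since $x$ is not fixed, the vector $\partial_u\Psi(0,x)$ is non-zero. We may assume that its first component is non-zero. Fix $w|\p$ and put
$$\Psi_y(u,s')=\Psi(u,y+(0,s')),\qquad s'=(s_2,\dots,s_n).$$
This map is invertible near the origin, on a neighbourhood whose size does not depend on $y$ once $y$ is close to $x$. So, for large $\kappa$, there are analytic functions $u(z)$ and $s'(z)$ on $\mathbb D_w$ with
$$\varphi(z)=\Psi_y(u(z),s'(z)),\qquad u(0)=0,\quad s'(0)=0,\quad |u|\le|p|,\quad\|s'\|\le1 .$$
Then $g_j\varphi(z)=\Psi_y(pj+u(z),s'(z))$.

Let $F$ be analytic on $B$ with $|F|\le1$. Then $F\circ\Psi_y=\sum a_{i,\gamma}u^is'^\gamma$ with $|a_{i,\gamma}|\le1$, and $\xi_c(F)=\sum a_{i,\gamma}\ell_{i,\gamma}(c)$, where
$$\ell_{i,\gamma}(c)=\sum_{j,\nu}c_{j,\nu}\,[z^\nu]\big((pj+u(z))^i\,s'(z)^\gamma\big).$$
This form is zero if $|\gamma|\ge k$, and its norm is at most $e^{C\kappa k}p^{-i}$. The number of pairs with $|\gamma|<k$ and $i<\lfloor Nk/2n\rfloor$ is at most
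$$\frac{Nk}{2n}\binom{k+n-2}{n-1}\le\frac{R_k}2 .$$
So Corollary \ref{cor_gain} applies with $G=N/2n$, and gives $N\le C\kappa=C\epsilon pN$. As $C$ is independent of $\epsilon$, this is a contradiction.

\medskip\noindent
{\bf Case (2).} Let $v_0$ be a place of $K$ above the given archimedean place. We may assume that $P$ is fixed. Choose holomorphic coordinates $(t',t'')$ at $P$ in which the local stable manifold, attached to the eigenvalues of modulus less than $1$, is $\{t''=0\}$. It contains $f^j(x)$ for large $j$, because the convergence is exponential. Choose $\rho$ so small that all forward images of $\{\|t'\|<\rho,\ t''=0\}$ stay very close to $P$.

For large $N$, take $g_j=f^{N+j}$ for $1\le j\le N$, $T=2N$, and
$$U=\{\|t'\|<\rho,\ \|t''\|<e^{-C_3T}\},\qquad s=(t'/\rho,\ e^{C_3T}t''),\qquad\kappa=C_4T .$$
Choose first $C_3$ and then $C_4$ large. Since $f$ is Lipschitz and \'etale, these data form a configuration. Moreover $g_j$ maps the ball of radius $e^{-\kappa}$ about $x$ into $\{\|s\|\le\theta^{N/2}\}$. Corollary \ref{cor_cluster} gives $N^{1+1/n}\le CN$, which fails for large $N$.
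\end{proof}

\section{Large groups; Proofs of Theorems \ref{ThmC} and \ref{ThmA}}\label{sec_groups}

We begin with an analogue, for orbits of subvarieties, of Gromov's theorem on groups of polynomial growth. Write $\gamma_c(\Gamma)$ for the $c$-th term of the lower central series.

\begin{lem}\label{lem_nilp}
Let $\Gamma$ be a finitely generated group of automorphisms of $X$, and $W$ a subvariety with $\#\{gW\mid|g|\le T\}=O(T^n)$. Then there are a normal subgroup $\Gamma'$ of finite index and an integer $c$ such that $\gamma_c(\Gamma')$ stabilizes every translate of $W$.
\end{lem}

\begin{proof}
Enlarge $K$. Choose a point $a\in W(K)$ and a good place $\p$ such that $W$ has smooth reduction at $a$. Choose integral analytic coordinates $(t',t'')$ on the residue class of $a$, centred at $a$, with $W=\{t''=0\}$. Let $\Gamma'$ be a normal subgroup of finite index which fixes $a$ modulo $p^2$ and acts trivially on the tangent space modulo $p$. In the coordinates $s=t/p$, its elements are congruent to the identity modulo $p$. Since $\gamma_c(\Gamma')$ is normal in $\Gamma$, it suffices to show that it stabilizes $W$ for $c>n\log_2p$.

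For $g\in\Gamma'$, let $\ord(g)$ be the Gauss valuation of $s''\circ g(s',0)$, normalized by $\ord(p)=1$. The sets $\{g\mid\ord(g)\ge l\}$ are subgroups, and $\ord(g)=\infty$ exactly when $gW=W$. Hence, if $w_1,\dots,w_m\in\Gamma'$ have finite and strictly increasing valuations, the $2^m$ subvarieties
\begin{equation}\label{eq_distinct}
w_1^{\epsilon_1}\cdots w_m^{\epsilon_m}W,\qquad\epsilon_i\in\{0,1\},
\end{equation}
are distinct.

Suppose that some commutator $[g_1,[g_2,\dots,g_c]]$ of elements of $\Gamma'$ moves $W$. For $b=(b_1,\dots,b_c)$, put $w(b)=[g_1^{b_1},[g_2^{b_2},\dots,g_c^{b_c}]]$. By Theorem \ref{thm_poonen},
$$s''\circ w(b)(s',0)=\sum_\mu D_\mu(s')\,b^\mu$$
is an integral Tate series. It is non-zero, and it vanishes when some $b_i=0$. So all exponents that occur have $\mu_i\ge1$ for every $i$.

Take $b_i=p^{e_i}$ with $e_i\ge1$, and put $V(e)=\min_\mu(\ord D_\mu+\mu\cdot e)$. This function is strictly increasing in each $e_i$. By Dickson's lemma, only finitely many $\mu$ ever attain the minimum. So, off finitely many hyperplanes, the minimum is attained once and $\ord w(b)=V(e)$.

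For a large integer $E$, consider the lattice path which starts at $e^0$ and increases first $e_1$ by $E$, then $e_2$ by $E$, and so on. We can choose $e^0$ in a box independent of $E$ so that none of the $c$ segments starts on one of the hyperplanes. Then all but $O(1)$ points of the path avoid the hyperplanes. They give $m=cE-O(1)$ elements of $\Gamma'$ with distinct finite valuations and of length $O(p^E)$. By \eqref{eq_distinct}, we get $2^{cE}=O((Ep^E)^n)$. Thus $c\le n\log_2p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmC}]
Take $W$ as in \ref{setting}, and let $T$ be large. There are finitely many points of the model modulo $p^2$. So a fixed positive proportion of the subvarieties $gW$ with $|g|\le T$ can be listed without repetition as $g_1W,\dots,g_NW$, with all $g_jx$ congruent modulo $p^2$.

Take $v_0=\p$, the ball $B$ about $g_1x$, and $\kappa=CT$. Condition (b) holds because the $f_i$ are Lipschitz. Corollary \ref{cor_cluster}, with $\lambda=\log p$, gives $N^{1/n}\le CT$. This proves the first assertion. The second follows from Lemma \ref{lem_nilp}.
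\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmA}]
Lemma \ref{lem_basic}(2) gives the ``if'' part, and also $\alpha_\F\le\delta$. Conversely, let $x\in Z$. Take $W$ from Theorem \ref{ThmC}, and let $Y$ be the Zariski closure of $\bigcup_{g\in\Gamma}gW$. It is invariant and contains $\Gamma x$. By Lemma \ref{lem_basic}(1), it suffices to show that its components are slow. Suppose that one of them is not.

\medskip\noindent
{\bf Step 1.} The translates of $W$ have bounded degree.

Let $G^0$ be the identity component of the Zariski closure of $\Gamma$ in $\GL(\N^1(X))$. Take $\Gamma'$ and $c$ from Lemma \ref{lem_nilp}, and shrink $\Gamma'$ so that it maps into $G^0$. Put $\Gamma''=\gamma_c(\Gamma')$. As $G^0$ is perfect, the image of $\Gamma''$ is Zariski dense in $G^0$. Therefore a polynomial function $\psi(g)$ of $g^*$ with $\psi(g\nu)=\psi(g)$ for all $g\in\Gamma$ and $\nu\in\Gamma''$ is constant on the cosets $g\Gamma'$. In particular it is bounded on $\Gamma$. Apply this to $\psi(g)=\deg(gW)=(g^*H)^{\dim W}\cdot W$.

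\medskip\noindent
{\bf Step 2.} We choose a nef class and a curve.

In the image of $\N^1(X)\to\N^1(Y)$, the classes which are nef on $Y$ form a closed salient cone with non-empty interior, preserved by $\Phi$. The spectral radius $\delta'$ of $\Phi$ there is at least $\delta$. By the Perron--Frobenius theorem \cite{Bir67}, the cone contains a class $D\ne0$ with $\Phi D=\delta'D$. If $Y'\subseteq Y$ has dimension $e\ge1$, then $\delta'^k\,D\cdot H^{e-1}\cdot Y'\le Cu_k(Y')$. So $D$ is numerically trivial on every slow $Y'$, by \eqref{eq_sub}. Hence every $g^*D$ is nef on $Y$ and trivial on all translates of $W$.

Let $Y_1$ be a component of $Y$ on which $D\ne0$. By Step 1, the translates of $W$ contained in $Y_1$ lie in finitely many components of the Hilbert scheme. Some irreducible component $\mathcal W$ of their closure parametrizes a family which covers $Y_1$. Its general member is integral, and every $g^*D$ is trivial on it. The group $\Gamma''$ fixes a dense subset of $\mathcal W$, so it preserves every member. Let $E\subseteq Y_1$ be a general complete intersection curve. Then $D\cdot E>0$.

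\medskip\noindent
{\bf Step 3.} We have $g^*D\cdot\nu(E)=g^*D\cdot E$ for all $g\in\Gamma$ and $\nu\in\Gamma''$.

There is a smooth curve $E'$, finite over $E$, with a map to $\mathcal W$ such that the member $W_\zeta$ over the generic point $\zeta$ is geometrically integral and contains the image of $\zeta$. It then contains $\nu(\zeta)$ as well. If the two points coincide, there is nothing to prove. Otherwise, join them by a geometrically irreducible curve in $W_\zeta$. After a further finite cover of $E'$, this gives a smooth projective surface fibred over $E'$, with a morphism to $Y$, and with two sections which map onto $E$ and $\nu(E)$ with the same degree.

The pullback of $g^*D$ to this surface is nef and has degree zero on the fibres. By the Hodge index theorem, it is numerically a multiple of a fibre. So it has the same degree on the two sections.

\medskip\noindent
{\bf Step 4.} By Steps 1 and 3, the function $\psi(g)=g^*D\cdot E$ is bounded on $\Gamma$. But its average over the words of length $k$ is $\delta'^k\,D\cdot E$, which tends to infinity. This contradiction proves the theorem.
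\end{proof}

\section{Further Questions}\label{sec_further}

For a single \'etale map and an arbitrary point, condition (b) of Definition \ref{defn_conf} holds with $\kappa=CT$. The proof of Theorem \ref{ThmB}(1) then yields only $N\le CN$. The $p$-adic gain from $N$ orbit points has the same order as the loss caused by expansion at the other places. What the proof does show is that a counterexample to Conjecture \ref{conj_ks} for an \'etale map must be exponentially unstable at some archimedean place or place of bad reduction.

\begin{ques}\
\begin{itemize}
\item[(1)] Can the stability hypotheses be removed from Theorem \ref{ThmB}?
\item[(2)] In Theorem \ref{ThmA}, do finitely many slow subvarieties contain all points of $Z_\F$ of bounded degree? This is the analogue of Conjecture \ref{conj_sand}.
\item[(3)] Does Theorem \ref{ThmC} hold for ramified endomorphisms?
\end{itemize}
\end{ques}

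\begin{thebibliography}{MMSZ}

\bibitem[Bir67]{Bir67} G.~Birkhoff, Linear transformations with invariant cones, Amer. Math. Monthly \textbf{74} (1967), 274--276.

\bibitem[BP89]{BP89} E.~Bombieri and J.~Pila, The number of integral points on arcs and ovals, Duke Math. J. \textbf{59} (1989), 337--357.

\bibitem[BV83]{BV83} E.~Bombieri and J.~Vaaler, On Siegel's lemma, Invent. Math. \textbf{73} (1983), 11--32.

\bibitem[BC22]{BC22} J.-B.~Bost and F.~Charles, Quasi-projective and formal-analytic arithmetic surfaces, preprint (2022).

\bibitem[CD24]{CD24} S.~Cantat and R.~Dujardin, Finite orbits for large groups of automorphisms of projective surfaces, Compos. Math. \textbf{160} (2024), 120--175.

\bibitem[CX18]{CX18} S.~Cantat and J.~Xie, Algebraic actions of discrete groups: the $p$-adic method, Acta Math. \textbf{220} (2018), 239--295.

\bibitem[Cha89]{Cha89} M.~Chardin, Une majoration de la fonction de Hilbert et ses cons\'equences pour l'interpolation alg\'ebrique, Bull. Soc. Math. France \textbf{117} (1989), 305--318.

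\bibitem[HB02]{HB02} D.~R.~Heath-Brown, The density of rational points on curves and surfaces, Ann. of Math. \textbf{155} (2002), 553--595.

\bibitem[HZ23]{HZ23} F.~Hu and G.~Zhong, Canonical heights for abelian group actions of maximal dynamical rank, arXiv:2311.17759.

\bibitem[Kaw06]{Kaw06} S.~Kawaguchi, Canonical heights, invariant currents, and dynamical eigensystems of morphisms for line bundles, J. Reine Angew. Math. \textbf{597} (2006), 135--173.

\bibitem[Kaw08]{Kaw08} S.~Kawaguchi, Projective surface automorphisms of positive topological entropy from an arithmetic viewpoint, Amer. J. Math. \textbf{130} (2008), 159--186.

\bibitem[KS16]{KS16} S.~Kawaguchi and J.~H.~Silverman, On the dynamical and arithmetic degrees of rational self-maps of algebraic varieties, J. Reine Angew. Math. \textbf{713} (2016), 21--48.

\bibitem[LS21]{LS21} J.~Lesieutre and M.~Satriano, Canonical heights on hyper-K\"ahler varieties and the Kawaguchi--Silverman conjecture, arXiv:1802.07388.

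\bibitem[Mat23]{Mat23} Y.~Matsuzawa, Recent advances on Kawaguchi--Silverman conjecture, arXiv:2311.15489.

\bibitem[MMSZ]{MMSZ} Y.~Matsuzawa, S.~Meng, T.~Shibata and D.-Q.~Zhang, Non-density of points of small arithmetic degrees, J. Geom. Anal. \textbf{33} (2023).

\bibitem[MW24]{MW24} Y.~Matsuzawa and L.~Wang, Arithmetic degrees and Zariski dense orbits of cohomologically hyperbolic maps, arXiv:2212.05804.

\bibitem[Mel19]{Mel19} J.~Mello, The dynamical and arithmetical degrees for eigensystems of rational self-maps, Bull. Braz. Math. Soc.

\bibitem[MZ22]{MZ22} S.~Meng and D.-Q.~Zhang, Kawaguchi--Silverman conjecture for certain surjective endomorphisms, Doc. Math. \textbf{27} (2022), 1605--1642.

\bibitem[Poo14]{Poo14} B.~Poonen, $p$-adic interpolation of iterates, Bull. Lond. Math. Soc. \textbf{46} (2014), 525--527.

\bibitem[SXY25]{SXY25} J.~Song, J.~Xie and S.~Yang, Arithmetic degrees are cohomological Lyapunov multipliers, arXiv:2507.17643.

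\bibitem[Wal91]{Wal91} M.~Waldschmidt, Fonctions auxiliaires et fonctionnelles analytiques I, II, J. Analyse Math. \textbf{56} (1991), 231--279.

\end{thebibliography}

\end{document}
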